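\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{say}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\simq}{\sim_{\Q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Br}{\operatorname{Br}}

\title{Rationally connected varieties that do not become Fano\\ after adding $n$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$ we construct a rationally connected complex variety $X$ such that $X\times\PP^n$ is not birational to the underlying variety of a $\Q$-Fano pair. Along the way we show that the minimal log canonical centers of Calabi--Yau pairs of Fano type are birationally bounded, once the dimension and the index are fixed.
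\end{abstract}

Cascini and Gongyo asked whether every rationally connected variety is birational to a variety of {\it Fano type}, that is, to the underlying variety of a $\Q$-Fano pair \cite{CG}. Krylov gave counterexamples \cite{Kry}, and Koll\'ar found conic bundles that have no birational model with pseudo-effective anticanonical class \cite{Kol17}. Both proofs use birational rigidity to list all Mori fiber spaces birational to the given variety.

Here we ask whether the difference between the two classes survives when $X$ is replaced by $X\times\PP^n$. The earlier arguments break down already for $n=1$. There is no list of the Mori fiber spaces birational to $X\times \PP^1$, and this product always has a model with effective anticanonical class \cite[Example 4]{Kol17}. The non-vanishing of the usual obstructions to stable rationality does not help either, since it also occurs on Fano varieties. Our main result is the following. I do not know of an earlier example for any $n\geq 1$.

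\begin{thm}\label{main}
For every $n$ there are integers $r$ and $b_0$ with the following property. Let $g\in\C[x,y]$ define a smooth curve $B\subset\PP^2$ of degree $\geq b_0$, and assume that each of $g(1,y),\dots,g(r,y)$ has a simple root. Let $X$ be a smooth projective model of
$$
\bigl(u_i^2-(x-i)v_i^2=g(x,y)\ :\ i=1,\dots,r\bigr)\subset {\mathbb A}^{2r+2}.
$$
Then $X$ is rationally connected, but $X\times\PP^n$ is not birational to a variety of Fano type.

More generally, no variety of Fano type of dimension $\leq \dim X+n$ has a dominant rational map to $X$ with rationally connected general fibers.
\end{thm}

For instance, we can take $g=x^b+y^b+1$ with $b\geq b_0$. The variety $X$ is birational to a fiber product of $r$ conic bundles over $\PP^2$. It has dimension $r+2$ and is rationally connected by \cite{GHS}.

Note that $X$, and even its dimension, depends on $n$. I cannot prove that one $X$ works for all $n$, and the proof gives no explicit values for $r$ and $b_0$. The next example shows that adding variables really can destroy the obstruction. It applies to the surfaces over $\Q$ in \cite[Theorem 1]{Kol17}.

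\begin{exmp}
Every conic bundle surface over $\PP^1_k$, where $\operatorname{char}k=0$, is stably birational over $k$ to a variety of Fano type.

Indeed, by Tsen's theorem its Brauer class is split by $E(t)$ for a finite Galois extension $E/k$, say of degree $e$. Thus the generic fiber is stably birational to a form of $\PP^{e-1}$ on which the Galois group acts through monomial matrices with entries in $E(t)$. Let $Y\to\PP^1_k$ be the descent of the normalized graph of the birational maps between the conjugates of $\PP^{e-1}\times\PP^1$. Geometrically, $Y$ is toric over a neighborhood of each point of $\PP^1$. The walls of its polyhedral complexes lie in hyperplanes $w_i-w_j=c\in\Z$, so the vertices are integral and the fibers are reduced. Hence $K_Y+\Theta\equiv-2F$, where $\Theta$ is the horizontal toric boundary and $F$ is a fiber. There is an effective, vertical $\Q$-divisor $D$ such that $\Theta-D$ is relatively ample. Then $\bigl(Y,(1-\epsilon)\Theta+\epsilon D\bigr)$ is a $\Q$-Fano pair for $0<\epsilon\ll1$.
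\end{exmp}

Varieties of Fano type are birationally unbounded \cite{Oka}. In \cite{Kol17} the role of a bounded object is played by a double section whose branch curve has degree $\leq 6$. The following is a substitute in all dimensions; see Definition \ref{source.defn} for the terminology. The klt case is due to Hacon and Xu \cite{HX}.

\begin{thm}\label{source.thm}
For all $N$ and $m$ there is a constant $C$ with the following property. Let $(Y,\Theta)$ be a Calabi--Yau pair of index $m$ over a field $k$ of characteristic $0$, where $Y$ is of Fano type and $\dim Y\leq N$. Then its source $(V,\Theta_V)$ satisfies
$$
[k_V:k]\leq C\quad\mbox{and}\quad \deg(V,\Theta_V)\leq C.
$$
In particular, the geometric components of these sources are birationally bounded.
\end{thm}

\begin{defn}
All fields have characteristic $0$. A geometrically integral, projective variety $Y$ is of {\it Fano type} if there is a klt pair $(Y,\Delta)$ such that $-(K_Y+\Delta)$ is ample. A {\it Calabi--Yau pair of index $m$} is a projective lc pair $(Y,\Theta)$ with $\Theta\geq0$ and $m(K_Y+\Theta)\sim0$. We may and do take $m$ even, so that this condition is preserved by adjunction.

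An {\it RC fibration} is a dominant rational map whose geometric generic fiber is irreducible and rationally connected. A composite of RC fibrations is an RC fibration \cite{GHS}. If an RC fibration $T\map S$ factors through a dominant map $T\map T'$, then $T'\map S$ is also an RC fibration.

{\it Bounded} means bounded in terms of the numerical data fixed in the statement at hand. Constructions on a bounded family of embedded varieties are carried out over the generic points of the parameter space and then spread out, using Noetherian induction. The results are therefore bounded and defined over the same field as the input. We often suppress pull-backs from the notation. We use \cite{BCHM} freely; the other main inputs are collected in Paragraph \ref{known}.
\end{defn}

\begin{defn}\label{source.defn}
Let $(Y,\Theta)$ be a geometrically integral Calabi--Yau pair of index $m$ over $k$. Its {\it source} is a minimal lc center $V$ of a dlt modification, equipped with the different $\Theta_V$. If $(Y,\Theta)$ is klt then $V=Y$. The source is a klt Calabi--Yau pair of index $m$. Up to crepant birational equivalence it depends only on the crepant birational class of $(Y,\Theta)$ \cite[4.40--4.45]{Kol13}.

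Set $k_V:=H^0(V,\OO_V)$. Uniqueness over $k_V$ shows that all components of $V\times_kk_V$ are birational to each other. Thus $k_V/k$ is Galois.

The {\it degree} $\deg(V,\Theta_V)$ is the infimum of the volumes, computed over $k_V$, of the big Weil divisors on the klt pairs that are crepant birational to $(V,\Theta_V)$ over $k_V$.
\end{defn}

\begin{say}[Outline of the proof of Theorem \ref{main}]
The symbols $(x-i,g)$ generate a subgroup $A\cong(\Z/2)^r$ of $\Br\C(x,y)$. It dies on $X$, and its residues along $B$ are independent. Let $Y$ be of Fano type, as in the theorem. We follow a tower of Mori fiber spaces down from $Y$ to the last base $T$ that still maps to $\PP^2$. The next step $T\to R$ has bounded fibers.

Choose a Calabi--Yau boundary of bounded index on $Y$. A minimal lc center that dominates $T$ gives a Galois cover $\tilde T\to T$, with group $G$. Theorem \ref{source.thm} implies that $\tilde T$ kills the residues of $A$ outside a bounded divisor on the generic fiber of $T\to R$. On the other hand, a Noether--Fano type argument produces a divisor outside this bounded locus along which the residues are independent. Thus $(\Z/2)^r$ is a subquotient of $G$.

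Finally, killing $A$ uses up $r$ dimensions, so $\dim T\leq n+2$. This bounds the rank of $G$ in terms of $n$ alone, a contradiction for large $r$.
\end{say}

\subsection*{Calabi--Yau fibrations over a bounded base}

Over algebraically closed fields, closely related boundedness results are proved in \cite{JJZ}. For the induction we need a polarization that is defined over the ground field. We construct it using Viehweg's fiber product method \cite{Vie}.

\begin{lem}\label{gen.lem}
Let $p:U\to Z$ be a contraction of normal projective varieties with generic fiber $F$, and let $H$ be very ample on $Z$. Let $Z^0\subset Z$ be open with complement of codimension $\geq2$, and set $U^0:=p^{-1}(Z^0)$. Let $\Delta\geq0$ be a $\Q$-divisor and $L$ a Weil divisor on $U^0$. Assume the following for some $a\geq0$ and $0<\epsilon<1$.
\begin{enumerate}
\item $aH-K_{U^0}-\Delta$ is $\Q$-linearly equivalent to an effective, vertical $\Q$-divisor.
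\item $L_F$ is very ample and $(F,\Delta_F+\epsilon D)$ is klt for every effective $D\simq L_F$.
\item $L$ is $\Q$-effective on $U^0$.
\end{enumerate}
Then $H^0(U^0,L+tH)$ spans $H^0(F,L_F)$ for every integer $t\geq (a+\dim Z+1)/\epsilon$.
\end{lem}

\begin{proof}
Let $t\geq0$ be the smallest integer for which these sections span. Choose an effective $D_0\simq L$ and a general $D_1\in|L+tH|$. Then $\Xi:=\Delta+\epsilon D_0+(1-\epsilon)D_1$ is klt on $F$.

Let $t'$ be an integer such that $a':=t'-(1-\epsilon)t-a>\dim Z$. On a suitable log resolution $W\to U$ we can write
$$
L_W+t'H\simq K_W+\Gamma+a'H.
$$
Here $L_W$ is a $\Z$-divisor that pushes forward to $L$ on $U^0$, and $\Gamma$ has snc support and effective push-forward to $U^0$. Over $F$ they are the pull-back of $L_F$ and the crepant pull-back of $\Xi_F$.

By Koll\'ar's vanishing theorem, the direct image of $\OO_W(L_W+t'H-\lfloor\Gamma\rfloor)$ on $Z$ is $0$-regular, hence globally generated. Its generic stalk is $H^0(F,L_F)$, and its sections give sections of $L+t'H$ on $U^0$. Thus $t\leq t'$. This shows that $t\leq(1-\epsilon)t+a+\dim Z+1$.
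\end{proof}

\begin{prop}\label{fib.prop}
Fix $N,m,v$. Let $(V,\Delta)$ be a geometrically integral, dlt Calabi--Yau pair over $k$ of index $m$ and dimension $\leq N$. Let $f:V\to Z$ be a contraction whose generic fiber is klt of degree $\leq v$. Let $H$ be an ample, base point free divisor on $Z$ with $H^{\dim Z}\leq v$.

Then there are a crepant model $(V^+,\Delta^+)\to(V,\Delta)$ with $\Delta^+\geq0$ and a Weil divisor $M$ on $V^+$, both defined over $k$, such that $|M|$ is birational and $\vol(M+H)$ is bounded.
\end{prop}

\begin{proof}
Set $d:=\dim Z$. By (\ref{known}.7), $H^i(Z,jH)=0$ for $i,j>0$. So $(d+2)H$ is very ample by Castelnuovo--Mumford regularity, and we may assume that $H$ is very ample.

{\it Step 1. A polarized model.} Let $V^+\to V$ be a $\Q$-factorial model that extracts exactly the horizontal exceptional divisors of log discrepancy $\leq1$. Its generic fiber has a birational contraction to every klt pair crepant birational to it. Hence there is an effective Weil divisor $L$ on $V^+$ that is big of volume $\leq v+1$ on the generic fiber.

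Let $\Delta^h$ be the horizontal part of $\Delta^+$, and let $f':V'\to Z$ be the relative canonical model of the klt pair $(V^+,\Delta^h+\eta L)$, where $0<\eta\ll1$. Then $V^+\map V'$ is a birational contraction, $m(K_{V'}+\Delta')\sim0$, and $L$ is ample on the generic fiber $F$ of $f'$. By (\ref{known}.4), after replacing $L$ by a bounded multiple, $L_F$ is very ample. This settles the case $d=0$, so assume that $d>0$.

The rank $\rho$ of $E:=f'_*\OO_{V'}(L)$ is bounded. Let $Z^0$ be the open set over which $Z$ is smooth, $f'$ is flat and $E$ is locally free, and let $V^0\subset V'$ be its preimage. We show that, for a suitable bounded $c$, the divisor
$$
M:=\rho L-\det E+(c+1)H
$$
has the required properties on $V^0$. We then extend $M$ to $V^+$ by giving large coefficients to the remaining prime divisors. The linear system stays birational, and the sections of multiples of $M+H$ on $V^+$ inject into those on $V^0$. The properties of $M$ can be checked over $\bar k$.

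{\it Step 2. $|M|$ is birational.} Let $U$ be the normalization of the main component of the $\rho$-fold fiber product of $V'$ over $Z$, with projections $p_i$. Over $Z^0$ the fiber product is flat and integral, and its codimension 1 points project to regular points of $V'$. Thus it is a local complete intersection at these points. Since normalization decreases the canonical divisor, $K_{U/Z}\leq\sum p_i^*K_{V'/Z}$ over $Z^0$, with equality on the generic fiber $F^\rho$.

Now $K_{V'/Z}+\Delta'\simq-K_Z$ and $K_Z+(d+1)H$ is effective. So the first assumption of Lemma \ref{gen.lem} holds for the boundary $\sum p_i^*\Delta'$, with $a=(\rho-1)(d+1)$. We use the divisor $\sum p_i^*L-\det E$, which is effective because $\det E\subset E^{\otimes\rho}$. By (\ref{known}.3), applied to $F^\rho$, the second assumption holds with $\epsilon$ bounded away from $0$.

Thus, for a bounded $c$, the sections of $\sum p_i^*L-\det E+cH$ span $H^0(F,L_F)^{\otimes\rho}$. This divisor is Cartier at the codimension 1 points of the diagonal $V^0$, so we can restrict these sections to it. We get sections of $M-H$ that embed $F$. Hence $|M|$ is birational.

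{\it Step 3. The volume is bounded.} Let $C\subset Z^0$ be a general complete intersection curve of $d-1$ members of $|H|$, and let $V_C\subset V^0$ be its preimage. Then $K_{V_C}+\Delta'|_{V_C}\simq(d-1)H$ and $f'_*\OO_{V_C}(L)=E|_C$.

Assume that $M+H-\tau H$ is $\Q$-effective on $V_C$. Choose a divisor $Q$ on $C$ such that
$$
0<\rho\deg Q+\deg E|_C-(c+2-\tau)H^d\leq\rho.
$$
Then $L+Q$ is $\Q$-effective on $V_C$. By Lemma \ref{gen.lem}, $E|_C(Q+c'H)$ is generically generated by global sections for a bounded $c'$, so its degree is $\geq0$. This gives
$$
\tau\leq\tau_0:=c+2+\rho+\rho c'.
$$

Filter $H^0\bigl(V^0,j(M+H)\bigr)$ by the successive orders of vanishing $i_1,\dots,i_d$ along the flag cut out by $d$ general members of $|H|$. A graded piece is zero unless $\sum i_\nu\leq j\tau_0$. Each piece injects into the space of sections over $H^d$ general fibers. Therefore
$$
h^0\bigl(V^0,j(M+H)\bigr)\leq(j\tau_0+1)^d\cdot H^d\cdot h^0(F,j\rho L_F)\quad\mbox{for } j\gg0.\qedhere
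$$
\end{proof}

\subsection*{Minimal log canonical centers}

\begin{say}[Towers of Mori fiber spaces]\label{tower}
Let $Y$ be of Fano type, $0<\dim Y\leq N$. Let $T_0\to Y$ be a $\Q$-factorial terminal modification. It is again of Fano type, and a Calabi--Yau boundary on $Y$ has effective crepant pull-back to $T_0$. Running the minimal model program repeatedly gives
$$
T_0\map T_0'\to T_1\map T_1'\to T_2\map\cdots\to(\mbox{point}),
$$
where the $T_i\map T_i'$ are birational contractions and the $T_i'\to T_{i+1}$ are Mori fiber spaces.

All these varieties are of Fano type. By (\ref{known}.5) they are $\delta$-lc for some $\delta=\delta(N)>0$. By (\ref{known}.2), a bounded multiple of the anticanonical class embeds the generic fiber of $T'_i\to T_{i+1}$ with bounded degree. Since $T_0$ is a Mori dream space, for each $i$ there is a small modification of $T_0$ on which the map to $T_i'$ is a morphism.
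\end{say}

The next lemma is a relative form of the usual construction of plt blow-ups.

\begin{lem}\label{plt.lem}
Let $(Y,\Theta)$ be a Calabi--Yau pair, where $Y$ is $\Q$-factorial and of Fano type. Let $f:Y\to T$ be a contraction, and let $Z\subsetneq T$ be minimal among the images of lc centers. Then there is an lc place $E$ of $(Y,\Theta)$ dominating $Z$ such that, on a suitable crepant model with effective boundary, the generic fiber of $E\to Z$ is of Fano type.
\end{lem}

\begin{proof}
Let $(Y,\Delta)$ be a $\Q$-Fano pair and set $\Theta_t:=(1-t)\Theta+t\Delta$. Let $c_t$ be the lc threshold of $I_Z\OO_Y$ with respect to $\Theta_t$. Then $c_t\to0$ as $t\to0$. Computing on a fixed log resolution shows that, for $0<t\ll1$, the lc places of $(Y,\Theta_t,I_Z^{c_t})$ are lc places of $(Y,\Theta)$. They dominate $Z$ by minimality.

Replace the ideal by a general $\Q$-divisor pulled back from $T$, and break ties using the ample class $-(K_Y+\Theta_t)$. We get an lc pair $(Y,\Xi)$ such that $-(K_Y+\Xi)$ is $f$-ample and exactly one of these places, call it $E$, remains. If $E$ is exceptional, extract it and slightly decrease the other coefficients of the boundary. In either case we obtain a plt pair $(Y',E+\Xi')$ whose log anticanonical class is ample over $T$.

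The divisor $E$ is normal, and the generic fiber of $E\to Z$ is geometrically connected by the connectedness theorem. It is of Fano type by adjunction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{source.thm}]
We use induction on $\dim Y$, the case $\dim Y=0$ being clear. Apply Paragraph \ref{tower} with the last step of the tower. After a crepant modification, $Y$ is $\Q$-factorial and has a contraction $f:Y\to T$, where $\dim T>0$ and $T$ carries a very ample divisor $H$ of bounded degree.

If every lc center dominates $T$, set $Z:=T$ and $E:=Y$. Otherwise take $Z$ and $E$ as in Lemma \ref{plt.lem}. Pass to a dlt modification on which $E$ appears.

In the second case $I_Z=f_*\OO_Y(-E)$, and $H^i\bigl(T,I_Z(jH)\bigr)=0$ for $i,j>0$ by (\ref{known}.7). So $I_Z\bigl((\dim T+1)H\bigr)$ is globally generated. Thus $Z$ has bounded degree in both cases.

Choose the source $V$ inside $E$. It dominates $Z$; let $V\to\tilde Z\to Z$ be the Stein factorization. The generic fiber of $V\to Z$ is the source of the generic fiber of $E\to Z$. The latter is crepant birational to a Calabi--Yau pair of index $m$ that is of Fano type and has dimension $<\dim Y$. By induction over $k(Z)$, both $\deg(\tilde Z/Z)$ and the degree of the generic fiber of $V\to\tilde Z$ are bounded.

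Hence $[k_V:k]$ is bounded, and $H$ pulls back to an ample, base point free divisor of bounded degree on $\tilde Z$. Proposition \ref{fib.prop}, applied over $k_V$, gives a birational linear system of bounded volume on a crepant model of $V$.
\end{proof}

\subsection*{Fibrations of bounded complexity}

From now on the ground field is $\C$ and $S:=\PP^2$. We fix a finite, nonzero $2$-torsion subgroup $A\subset\Br\C(S)$.

\begin{defn}
Let $T\map S$ be an RC fibration. A prime divisor $w$ over $T$ is {\it full} if the residue map $A\to H^1\bigl(\C(w),\Z/2\bigr)$ is injective. Full divisors lie over the ramification curve of $A$. So they do not dominate $S$, and each model of $T$ has only finitely many of them. An extension of a full divisor is again full if the ramification index is 1 and $\C(w)$ is algebraically closed in the new residue field.

Let $T\map R$ be another RC fibration and set $K:=\C(R)$. It has {\it complexity $\leq c$} if its generic fiber is birational over $K$ to a subvariety $T_K\subset\PP^c_K$ of degree $\leq c$, and some hypersurface of degree $\leq c$ contains $\operatorname{Sing}T_K$ and all full divisors on $T_K$, but does not contain $T_K$.
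\end{defn}

\begin{lem}\label{desc.lem}
Let $T\map T_1\map R$ be RC fibrations such that $\C(S)\subset\C(T_1)$. Assume that $T\map R$ has complexity $\leq c$, shown by the model $T_K$. Assume also that $T_1$ has a model $(T_1)_K\subset\PP^c_K$ such that the graph of $T_K\map(T_1)_K$ has degree $\leq c$. Then $T_1\map R$ has bounded complexity.
\end{lem}

\begin{proof}
Remove from the graph the preimage of the given hypersurface and the locus where it is not isomorphic to $T_K$. Outside a hypersurface section of bounded degree, $(T_1)_K$ is smooth and the rest of the graph is flat over it, with nonempty, geometrically integral fibers. The preimage of a full divisor that meets this open set would be a full divisor on $T_K$ outside the given hypersurface.
\end{proof}

The following is in the spirit of Sarkisov's theorem \cite{Sar}. Step 2 of the proof uses the variation of ample models as in \cite{HM}.

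\begin{prop}\label{rigid.prop}
For all $N,c$ there is a $b(N,c)$ with the following property. Assume that some smooth curve $B\subset S$ of degree $\geq b(N,c)$ is full. Let $T\map S$ be an RC fibration with $\dim T\leq N$. Then $\C(S)\subset\C(R)$ for every RC fibration $T\map R$ of complexity $\leq c$.
\end{prop}

\begin{proof}
We use induction on $\dim T$. Assume that $\C(S)\not\subset\C(R)$.

{\it Step 1. A boundary with a uniform coefficient.} Replace $T_K$ by a bounded log resolution, with a very ample divisor $H$ of bounded degree. Let $\bar D$ be a reduced snc divisor of bounded degree that contains the full divisors on $T_K$. Since $T_K$ is rationally connected, there is a rational $0<\epsilon\leq\frac12$, depending only on $c$, such that $K_{T_K}+\epsilon\bar D$ is not pseudo-effective.

Let $\tau$ be the smallest number such that $K_{T_K}+\epsilon\bar D+\tau H$ is pseudo-effective. The ample model of this divisor gives RC fibrations $T\map R_1\map R$ with $\dim R_1<\dim T$. The maps $T_K\map(R_1)_K$ form a bounded family. If $\C(S)\subset\C(R_1)$ then $R_1\map R$ has bounded complexity by Lemma \ref{desc.lem}, which contradicts the inductive assumption. So $\C(S)\not\subset\C(R_1)$.

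Choose a smooth projective model $W$ of $T$ that maps to $S$ and to $R$, whose generic fiber over $R$ maps to $T_K$, and on which $H$ extends to a big, base point free divisor. Let $\Lambda$ be the pull-back of $\OO_S(1)$ and $D$ the sum of the full divisors on $W$. Let $D'$ be the union of $D$, the birational transform of $\bar D$ and the divisors that are exceptional over $T_K$. We may assume that $D'$ is snc. Set
$$
\Theta:=\epsilon(D'-D)+\tau H+H_R,
$$
where $H_R$ is the pull-back of a sufficiently ample divisor on $R$. Here and below, semiample classes are represented by general $\Q$-divisors with small coefficients. Then $\Theta$ is big and $(W,\epsilon D+\Theta)$ is $\frac12$-lc.

Over $K$, the divisor $K_W+\epsilon D+\Theta$ is the pull-back of $K_{T_K}+\epsilon\bar D+\tau H$ plus an effective exceptional divisor. So it is $\Q$-effective on $W$. It becomes trivial on the general fibers over $R_1$ of a minimal model of $(T_K,\epsilon\bar D+\tau H)$, while the transform of $\Lambda$ is nonzero and effective on them. Thus
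$$
K_W+\epsilon D+\Theta-t\Lambda\quad\mbox{is not pseudo-effective for any } t>0. \eqno{(*)}
$$
If $\dim T=2$ and $\epsilon\deg B\geq3$, then $K_W+\epsilon D$ is $\Q$-effective, so $K_W+\epsilon D+\Theta$ is big. This contradicts $(*)$ and starts the induction.

{\it Step 2. Decreasing the dimension.} Now let $\dim T>2$. The general fiber of $W\to S$ is rationally connected and disjoint from $D$. Let $0<\lambda\leq1$ be the smallest number such that $K_W+\lambda\Theta$ is pseudo-effective on it. Let $s\geq0$ be the smallest number such that
$$
P:=K_W+\epsilon D+\lambda\Theta+s\Lambda
$$
is pseudo-effective. By \cite{BCHM} these numbers exist and are rational, and $P$ is $\Q$-effective. The divisor $P-t\Lambda$ is not pseudo-effective for any $t>0$. This holds by the choice of $s$ if $s>0$, and by $(*)$ if $s=0$.

By finiteness of models, there is a birational contraction $W\map Z$ that is a minimal model of $P+t\Lambda$ for all $0<t\ll1$. The ample models of $P+t\Lambda$ and of $P$ give contractions
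$$
Z\to T_1\to R_2.
$$
We have $\dim T_1<\dim T$, since $P+t\Lambda$ is not big on the general fiber of $W\to S$. We have $\C(S)\subset\C(T_1)$, since $P$ is $\Q$-effective. Finally $\C(S)\not\subset\C(R_2)$, for otherwise $jP-\Lambda$ would be effective for some $j>0$. So we get a contradiction by induction, once we show that $T_1\to R_2$ has bounded complexity.

{\it Step 3. Bounding the complexity.} Replace $Z$ and $T_1$ by their generic fibers over $R_2$. Then $(Z,\epsilon D+\lambda\Theta+s\Lambda)$ is $\frac12$-lc, its log canonical class is $\Q$-trivial and its boundary is big. In particular $Z$ is of Fano type, hence rationally connected. By (\ref{known}.2), $Z$ is geometrically bounded and $|-c_1K_Z|$ is birational for a bounded $c_1$. The full divisors on $Z$ are components of the transform of $D$. Their total degree is bounded because $-K_Z-\epsilon D$ is $\Q$-effective.

Over the algebraic closure, let $H_Z$ be very ample of bounded degree. Siu's inequality, applied to the moving part of $|-c_1K_Z|$ on a resolution, shows that $-c_2K_Z-H_Z$ is big for a bounded $c_2$. Therefore a general fiber $F$ of $Z\to T_1$ has $H_Z$-degree at most $\vol(-c_2K_F)$. This is bounded, again by (\ref{known}.2).

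Small deformations of the cycle $F$ are contracted by $Z\to T_1$, so they are again fibers. Thus $T_1$ is birational to an irreducible component of the Chow variety of cycles of bounded degree on $Z$. The maps $Z\map T_1$ therefore form a bounded family.

The image of $|-c_1K_Z|$ is a model of $Z$ defined over $\C(R_2)$. The Chow coordinates of the images of the fibers give a model of $T_1$ over the same field. Lemma \ref{desc.lem} applies to these models and completes the proof.
\end{proof}

\subsection*{Splitting Brauer classes}

The parity argument in the next proof is a variant of the $K$-theory computation in \cite[Section 2]{KM}.

\begin{lem}\label{dim.lem}
Let $F$ be a smooth, projective, geometrically rationally connected variety over a field $k$. If the kernel of $\Br k\to\Br k(F)$ contains $(\Z/2)^r$, then $\dim F\geq r$.
\end{lem}

\begin{proof}
The generators $\alpha_i$ are the obstructions to descending certain Galois invariant line bundles $L_i$ on $F_{\bar k}$. For $I\subset\{1,\dots,r\}$ set $L_I:=\bigotimes_{i\in I}L_i$. The dimension of each $H^j(F_{\bar k},L_I)$ is divisible by the index of $\sum_{i\in I}\alpha_i$, which is even for $I\neq\emptyset$. Since $\chi(\OO_F)=1$, the sum $\sum_I(-1)^{|I|}\chi(L_I)$ is odd. This sum is the Euler characteristic of $\prod_i(1-[L_i])\in K_0(F_{\bar k})$, which vanishes if $r>\dim F$.
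\end{proof}

\begin{lem}\label{rank.lem}
For every $d$ there is an $r(d)$ with the following property. Let $\tilde T\to T$ be a finite Galois cover of normal projective varieties of dimension $\leq d$, with group $G$. Assume that $T$ is rationally connected and that there is a contraction $V\to\tilde T$, where $(V,\Theta_V)$ is a Calabi--Yau pair of any dimension and index. Then every subgroup of $G$ is generated by $r(d)$ elements.
\end{lem}

\begin{proof}
Let $\tilde T\map W_0$ be the maximal rationally connected fibration. We may assume that $W_0$ is smooth and projective and that $G$ acts on it. The kernel of this action acts faithfully on the rationally connected generic fiber, so its subgroups have a bounded number of generators by (\ref{known}.9). It remains to treat the image $\bar G\subset\operatorname{Aut}W_0$.

The variety $W_0$ is not uniruled \cite{GHS}, so $K_{W_0}$ is pseudo-effective. Take a log resolution of $(V,\Theta_V)$ that maps to $W_0$, and add the exceptional divisors to the boundary. The resulting log canonical class is $\Q$-effective and has numerical dimension $0$. By (\ref{known}.8), $K_{W_0}$ has numerical dimension $0$. Then the quotient $W_0/\bar G$, with its branch divisor, has a minimal model $(Q,\Gamma)$ such that $K_Q+\Gamma\simq0$. The normalization $W$ of $Q$ in $\C(W_0)$ is klt and $K_W\simq0$.

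The pair $(Q,\Gamma)$ is klt and rationally connected, and its coefficients have the form $1-1/e$. By (\ref{known}.6), these coefficients lie in a finite set and $Q$ is bounded up to isomorphism in codimension one. The degree of $\Gamma\simq-K_Q$ is then also bounded. So there are only finitely many possibilities for the orbifold fundamental group $\pi$ of $(Q_{\rm reg},\Gamma)$.

There is an exact sequence $1\to\pi_1(W_{\rm reg})\to\pi\to\bar G\to1$. By (\ref{known}.10), $\pi$ is virtually abelian. It is also finitely generated, so its subgroups have a bounded number of generators. The same then holds for $\bar G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Set $r:=r(n+2)+1$ and $N:=r+2+n$. Below, bounded means bounded in terms of $N$. Let $A\subset\Br\C(S)$ be generated by the symbols $(x-i,g)$. Their residues along $B$ are the classes of the $x-i$ modulo squares. These are independent, since each $x-i$ has a simple zero on $B$ where the others are units. Thus $A\cong(\Z/2)^r$ and $B$ is full.

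Assume that $Y\map X$ is an RC fibration, where $Y$ is of Fano type and $\dim Y\leq N$. Then $Y\map S$ is an RC fibration and $A$ dies in $\Br\C(Y)$.

In the tower of Paragraph \ref{tower}, let $j$ be the largest index such that $\C(S)\subset\C(T_j)$. Set
$$
T:=T'_j,\qquad R:=T_{j+1},\qquad K:=\C(R).
$$
Then $T\map S$ is an RC fibration and $\C(S)\not\subset K$. The generic fiber $T_K$ has a very ample divisor $H$ of bounded degree. We may assume that $f:Y\to T$ is a morphism. By (\ref{known}.1) there is a Calabi--Yau pair $(Y,\Theta)$ of bounded index.

Pass to a dlt modification. Let $V$ be minimal among $Y$ and those lc centers that dominate $T$, and let $V\to\tilde T\to T$ be the Stein factorization. The generic fiber of $V\to T$ is the source of the generic fiber of $f$. So $\tilde T\to T$ is Galois; call its group $G$. The classes in $A$ extend to the regular local ring $\OO_{Y,V}$, whose Brauer group injects into $\Br\C(Y)$. Hence $A$ dies in $\Br\C(V)$.

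By Theorem \ref{source.thm}, both $|G|$ and the degree of the generic fiber of $V\to\tilde T$ are bounded. Apply Proposition \ref{fib.prop} to $V_K\to\tilde T_K$, over the algebraic closure of $K$ in $\C(\tilde T)$. We get that $V_K\to\tilde T_K\to T_K$ lies in a bounded family, after replacing $V_K$ by a birational model $\bar V_K$. So there is a hypersurface section $\Sigma\subsetneq T_K$ of bounded degree such that, over $T_K\setminus\Sigma$,
\begin{enumerate}
\item $T_K$ is smooth and $\tilde T_K\to T_K$ is \'etale, and
\item $\bar V_K\to\tilde T_K$ is flat with geometrically integral fibers.
\end{enumerate}

If $\Sigma$ contained all full divisors on $T_K$, then $T\to R$ would have complexity $\leq c$ for some $c=c(N)$. Set $b_0:=b(N,c)$. Proposition \ref{rigid.prop} then shows that there is a full divisor $w\subset T_K$ that is not contained in $\Sigma$. This has two consequences.

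First, $A\to\Br\C(T)$ is injective. Applying Lemma \ref{dim.lem} to a resolution of the generic fiber of $f$ gives
$$
\dim T\leq\dim Y-r\leq n+2.
$$
By Lemma \ref{rank.lem}, every subgroup of $G$ is generated by $r-1$ elements.

Second, let $\tilde w\subset\tilde T_K$ lie over $w$. Its preimage in $\bar V_K$ defines a discrete valuation of $\C(V)$ with ramification index 1 over $w$, and $\C(\tilde w)$ is algebraically closed in its residue field. Since $A$ dies in $\Br\C(V)$, the $r$ independent residues along $w$ become squares in $\C(\tilde w)$. So $(\Z/2)^r$ is a quotient of $\operatorname{Gal}\bigl(\C(\tilde w)/\C(w)\bigr)\subset G$. This is a contradiction.
\end{proof}

\subsection*{Boundedness and finiteness theorems}

\begin{say}\label{known}
We list the results that we used, stated over an algebraically closed field. The constants depend only on the dimension and on the numbers that appear in the assumptions.
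\begin{enumerate}
\item A variety of Fano type underlies a Calabi--Yau pair of bounded index \cite{Bir19}.

\item The varieties $Z$ that carry an $\epsilon$-lc pair $(Z,\Theta)$ with $\Theta$ big and $K_Z+\Theta\simq0$ form a bounded family. For a bounded $c$, the system $|-cK_Z|$ is birational and has bounded volume. It is very ample if $Z$ is Fano \cite{Bir19,Bir21}.

\item Let $(F,\Delta)$ be a klt Calabi--Yau pair of index $m$, and let $L$ be very ample of volume $\leq v$. There is a uniform $\epsilon>0$ such that $(F,\Delta+\epsilon D)$ is klt for every effective $D\simq L$ \cite[Theorem 1.8]{Bir21}.

\item Let $(F,\Delta)$ be a klt Calabi--Yau pair of index $m$, and let $L$ be an ample Weil divisor of volume $\leq v$. Then these data are bounded, and a bounded multiple of $L$ is very ample \cite[1.4--1.8]{Bir23a}.

\item The base of a $\Q$-factorial, $\epsilon$-lc Mori fiber space is $\delta$-lc for a uniform $\delta>0$ \cite[Corollary 1.2]{Bir23b}.

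\item Let $(Q,\Gamma)$ be a projective, rationally connected klt pair with $K_Q+\Gamma\simq0$ and coefficients of the form $1-1/e$. Then its index is bounded, and $Q$ is bounded up to isomorphism in codimension one \cite[1.6 and 1.8]{Bir23b}.

\item Let $(Y,\Theta)$ be a Calabi--Yau pair, $f:Y\to T$ a morphism to a projective variety and $H$ an ample Cartier divisor on $T$. Let $I$ be either $\OO_Y$ or the ideal of an lc center. Then $H^i\bigl(T,f_*I\otimes\OO_T(H)\bigr)=0$ for $i>0$. This is the Ambro--Fujino vanishing theorem \cite[Theorem 6.3]{Fuj11}.

\item For a contraction $(V,\Delta)\to W$ from a projective, log smooth lc pair to a smooth variety, with general fiber $F$, one has
$\kappa_\sigma(K_V+\Delta)\geq\kappa(K_F+\Delta_F)+\kappa_\sigma(K_W)$. This is due to Nakayama; see \cite{Fuj20}. A klt pair with $\kappa_\sigma=0$ has a minimal model with $\Q$-trivial log canonical class \cite{Gon}.

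\item A finite group of birational automorphisms of a rationally connected variety of dimension $d$ has an abelian subgroup of bounded index that is generated by $d$ elements \cite{PS,Bir21}.

\item If $W$ is a complex, projective klt variety with $K_W\equiv0$, then $\pi_1(W_{\rm reg})$ is virtually abelian \cite[Theorem 1.3]{FGSW}.
\end{enumerate}
\end{say}

\end{document}
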